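\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Cs}{$C^*$-al\-ge\-bra}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\cer}{\mathrm{cer}}
\newcommand{\cel}{\mathrm{cel}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Exponential rank of $C^*$-algebras: a bound by the stable rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
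\maketitle

\begin{abstract} \noindent
We show that every \Cs{} of finite topological stable rank has finite
exponential rank. If $A$ is unital and has stable rank $d$, then
$\cer(A) \le 4d+6+\ep$. No simplicity, nuclearity or comparison
hypothesis is needed, and linear growth in $d$ cannot be avoided.

We show further that all the exponentials but one can be taken with
exponents of norm less than $\pi$, and that the remaining one can be
taken to almost commute with any given finite set of commuting normal
elements. It follows that homotopic projections in $A$ are at
rectifiable distance at most $(4d+5)\pi$.
\end{abstract}

\section{Introduction} \label{sec:intro}

\noindent Each element of the identity component $U_0(A)$ of the
unitary group of a unital \Cs{} $A$ is a finite product of exponentials
$\exp(ih)$, with $h$ self-adjoint. The \emph{exponential rank} of
Phillips and Ringrose (see \cite{Ring} and \cite{Phi:survey}) counts the
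factors. One writes $\cer(A) \le n$ if $n$ factors always suffice, and
$\cer(A) \le n+\ep$ if the products of $n$ exponentials are dense in
$U_0(A)$. The latter implies $\cer(A) \le n+1$. The \emph{exponential
length} $\cel(u)$ is the infimum of the sums $\sum_j \|h_j\|$ over all
factorizations $u = \prod_j \exp(ih_j)$.

Phillips discovered in \cite{Phi:howmany} that exponential rank behaves
like a dimension. If $X$ is a compact manifold and $n \ge 2$, then some
elements of $U_0(C(X) \otimes M_n)$ need at least about $\dim(X)/n^2$
exponentials, whereas four are enough when $n$ is large in comparison
with $\dim(X)$. Small values of the exponential rank have been
established for a number of classes. Lin proved that $\cer(A) \le 1+\ep$
when $A$ has real rank zero, \cite{Lin:rr0}. The same estimate holds for
simple AH-algebras with no dimension growth, \cite{Phi:limits}, and for
separable simple $\mathcal Z$-stable \Cs s of rational tracial rank at
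most one, \cite{Lin:Z}. Phillips showed in \cite{Phi:Oinfty} that
$\cer(A \otimes \mathcal O_\infty) \le 2+\ep$ for every $A$, and Elliott,
Li and Niu recently computed the exponential rank of a class of reduced
free products, \cite{ELN}.

These results use an abundance of projections, a concrete model for the
algebra, tensorial absorption, or a classification theorem. It is
natural to ask if a bound on the dimension alone is enough. The basic
notion of dimension for \Cs s is Rieffel's (topological) \emph{stable
rank}, \cite{Rie}: $\sr(A)$ is the least $d$ for which the left
invertible columns are dense in $A^d$.

\begin{question} \label{q1}
Is the exponential rank of a \Cs{} bounded by a function of its stable
rank?
\end{question}

\noindent We know of no such bound in the literature, even for stable
rank one. The difficulty is that stable rank is a condition on small
perturbations, while the paths that connect a unitary to the identity
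can be arbitrarily long, already in $C([0,1])$.

We answer Question~\ref{q1} in the affirmative. Our main result,
Theorem~\ref{thm:main}, says that if $\sr(A) \le d$, then each
$u \in U_0(A)$ is a limit of products
$$\exp(ih_1)\exp(ih_2) \cdots \exp(ih_{4d+5})\exp(ih), \qquad
\|h_j\| < \pi.$$
Thus all the unbounded behaviour in $U_0(A)$ is carried by a single
exponential. Moreover, $h$ can be chosen to almost commute with a
prescribed finite set of commuting normal elements. The constants are
not optimal, but the examples of Phillips show that the bound must grow
linearly with $d$.

Real rank is at most $2\,\sr(A)-1$, \cite{BroPed}, and it can be finite
when the stable rank is infinite. Our methods do not decide the
following stronger question.

\begin{question} \label{q2}
Is the exponential rank of a \Cs{} bounded by a function of its real
rank?
\end{question}

\noindent The proof replaces a long product of exponentials by a large
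self-adjoint matrix over $A$. This device has classical roots. The
matrices we use are Liv\v{s}ic's triangular models, \cite{Bro}, and their
signature plays the role of a Maslov index, as in the theory of Sturm
sequences of Barge and Lannes, \cite{BarLan}. The Lanczos algorithm and
Gauss quadrature also appear, with coefficients in $A$.

Section~2 collects the consequences of finite stable rank that we need.

In Section~3 we associate a unitary to a bordered self-adjoint matrix,
and we show that a bound on the length of a Krylov sequence gives a bound
on the exponential length of that unitary.

In Section~4 we prove that the unitary has small exponential length
whenever the matrix is definite on two free submodules that together
have small corank. The size of the matrix plays no role.

In Section~5 we show that this situation can always be reached by adding
a diagonal matrix whose entries are functions of \emph{one} self-adjoint
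element. The main step compresses a self-adjoint matrix into the
commutant of an Abelian sub-\Cs. It is a counterpart, for finite stable
rank, of the matrix diagonalization in strongly purely infinite \Cs s
studied by Kirchberg and R\o rdam in \cite{KirRor}.

The main result is proved in Section~6. Section~7 applies it to matrix
algebras, to paths of projections, and to commutators.

\section{Preliminaries} \label{sec:prelim}

\noindent Throughout the paper $A$ is a unital \Cs{} with
$\sr(A) \le d < \infty$. Elements of $A^k$ are columns, $A^k$ is a right
Hilbert $A$-module, and $M_{k,l}(A)$ is the space of $k \times l$
matrices. A matrix $S$ is an \emph{isometry} if $S^*S=1$. The scalar
column of length $k$ whose entries are all $1$ is denoted by $\one_k$.
We often use that a positive matrix over $A$ is invertible if and only if
it is injective in every unital representation of $A$.

The left invertible columns are dense in $A^k$ for all $k \ge d$. We
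shall also use Rieffel's theorem that $GL_k(A)$ acts transitively on the
left invertible columns in $A^k$ when $k \ge d+1$, see
\cite[Section~4]{Rie}. The next lemma lists some standard consequences.

\begin{lemma} \label{lm:sr}
\begin{enumerate}
\item[(i)] If $k \ge d+1$, then each isometry in $A^k$ is the first
column of a unitary in $M_k(A)$.
\item[(ii)] If $k \ge d$ and $X$ is a module with
$X \oplus A^l \cong A^{k+l}$, then $X \cong A^k$.
\item[(iii)] If $k \ge d+l$, $f_1, \dots, f_l \in A^k$, and $\ep>0$, then
there is an isometry $S \in M_{k,k-l}(A)$ with $\|f_j^*S\| < \ep$ for all
$j$.
\item[(iv)] If $N \ge D+d-1$, then the right invertible matrices are
dense in $M_{D,N}(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By transitivity, a left invertible column in $A^k$, $k \ge d+1$, is the
first column of an invertible matrix. The Gram--Schmidt process gives
(i), and cancelling one copy of $A$ at a time gives (ii).

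For (iii), approximate $f_1$ by a left invertible column $f$ and complete
$f(f^*f)^{-1/2}$ to a unitary. The other $k-1$ columns form an isometry
$S_1$ with $f^*S_1=0$. Continue with $S_1^*f_2, \dots, S_1^*f_l$ in
$A^{k-1}$.

For (iv), we pass to adjoints and use induction on $D$, the case $D=1$
being clear. Let $D \ge 2$ and take an $N \times D$ matrix. After a small
perturbation its first column is left invertible. By (i) we can multiply
by a unitary so that this column becomes $(\beta,0,\dots,0)^t$ with
$\beta$ invertible. Now perturb the lower right $(N-1)\times(D-1)$ block
to a left invertible one.
\end{proof}

\noindent Let $\omega$ be a free ultrafilter on $\N$, and let $A_\omega$
be the norm ultrapower of $A$. It is \emph{countably saturated},
\cite{FHS}. We need only the following instance. Consider countably many
$^*$-polynomial equations, with coefficients in $A_\omega$, in finitely
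many unknown contractions. If each finite subsystem has arbitrarily good
approximate solutions in $A_\omega$, then the system has an exact
solution in $A_\omega$.

\begin{lemma}[cf.\ \cite{FarRor}] \label{lm:ultra}
We have $\sr(A_\omega) \le d$. If $k \ge d+l$ and
$f_1, \dots, f_l \in A_\omega^k$, then there is an isometry
$V \in A_\omega^k$ with $f_j^*V=0$ for all $j$.
\end{lemma}

\begin{proof}
Each $x \in A_\omega^d$ is represented by a sequence of left invertible
columns. Their polar parts define an isometry $w \in A_\omega^d$ with
$x = w|x|$, and $w(|x|+\ep)$ is left invertible for every $\ep>0$. The
second claim follows from Lemma~\ref{lm:sr}~(iii), applied to $A_\omega$,
and saturation.
\end{proof}

\noindent Self-adjoint matrices $q$ and $g^*qg$, with $g$ invertible, are
called \emph{congruent}.

\begin{definition} \label{def:inertia}
A self-adjoint matrix $q \in M_M(A)$ has \emph{inertia at least $(p,n)$}
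if there are $T_+ \in M_{M,p}(A)$ and $T_- \in M_{M,n}(A)$ with
$$T_+^*qT_+ \ge 1, \qquad T_-^*qT_- \le -1.$$
\end{definition}

\noindent It suffices that $\pm T_\pm^*qT_\pm$ be positive and
invertible. The property is invariant under congruence.

\begin{lemma} \label{lm:inertia}
Suppose that $q$ has inertia at least $(p,n)$.
\begin{enumerate}
\item[(i)] If $p,n \ge d+1$ and $f,g \in A^M$, then $q + fg^*+gf^*$ has
inertia at least $(p-1,n-1)$.
\item[(ii)] If $p \ge d+1$ and $q = \alpha \oplus q'$ with
$\alpha \in A$ positive, then $q'$ has inertia at least $(p-1,n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Lemma~\ref{lm:sr}~(iii) gives isometries $S_\pm$, each with one
column less than $T_\pm$, such that $\|f^*T_\pm S_\pm\|$ is as small as we
please. Use $T_\pm S_\pm$.

(ii). Choose an isometry $S \in M_{p,p-1}(A)$ such that the first row of
$T_+S$ is small, and delete the first rows of $T_+S$ and of $T_-$.
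\end{proof}

\section{Realizations of unitaries by self-adjoint matrices}
\label{sec:real}

\noindent The results of this section do not depend on the stable rank.
A \emph{triple of size $M$} is a triple $(b,v,q)$ with $b \in A_\sa$,
$v \in A^M$ and $q \in M_M(A)_\sa$. We call it \emph{regular} if
$q^2+vv^*$ is invertible. Put
$$H = \begin{pmatrix} b & v^* \\ v & q \end{pmatrix}, \qquad
P = \begin{pmatrix} 1 & 0 \\ 0 & 0 \end{pmatrix}.$$
If the triple is regular, then $H+iP$ is invertible. Indeed, suppose that
a vector $(\xi,x)$ in some representation is killed by $H+iP$ or by
$H-iP$. Taking imaginary parts of inner products gives $\xi=0$. Then
$v^*x=0$ and $qx=0$, so $x=0$. Let $G \in A$ be the upper left entry of
$(H+iP)^{-1}$, and define
$$U(b,v,q) = 2iG-1.$$
The resolvent identity gives $G-G^* = -2iGG^* = -2iG^*G$, so $U(b,v,q)$ is
unitary. It depends continuously on the regular triple.

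It is usually easier to compute with the equations
\begin{equation} \label{eq:system}
qx+v\xi = 0, \qquad \eta = b\xi+v^*x, \qquad \xi,\eta \in A, \; x \in A^M.
\end{equation}
They say that $(H+iP)(\xi,x) = (\eta+i\xi,0)$. Hence each solution
satisfies $\xi = G(\eta+i\xi)$, that is,
\begin{equation} \label{eq:U}
U(b,v,q)(\xi-i\eta) = \xi+i\eta,
\end{equation}
and there is a solution with $\xi-i\eta=1$. So $U(b,v,q)$ is determined
by the set of pairs $(\xi,\eta)$ that occur in \eqref{eq:system}. In
particular, regularity and the unitary are both unchanged by a
\emph{congruence} $(b,v,q) \mapsto (b,g^*v,g^*qg)$, with $g$ invertible.
All of this remains true if $A^M$ is replaced by a finitely generated
projective Hilbert module.

\begin{lemma} \label{lm:cyclic}
The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $(q-\lambda)^2+vv^*$ is invertible for all $\lambda \in \R$.
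\item[(ii)] In no representation of $A$ does $q$ have an eigenvector that
is killed by $v^*$.
\item[(iii)] The Krylov matrix $(v,qv, \dots, q^{N-1}v) \in M_{M,N}(A)$ is
right invertible for some $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The implications (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) are clear.
Suppose that (iii) fails. The increasing sequence
$\sum_{j<N} q^jvv^*q^j$ then consists of non-invertible positive
elements. By weak-$^*$ compactness some state of $M_M(A)$ vanishes on all
of them. In its GNS representation there is a non-zero closed
$q$-invariant subspace on which $vv^*$ vanishes. Condition (i) fails for
any $\lambda$ in the spectrum of the restriction of $q$ to this subspace.
\end{proof}

\noindent A triple that satisfies these conditions is called
\emph{cyclic}. Cyclic triples are regular, and by (iii) they form an open
set.

Put $c(t) = (t-i)(t+i)^{-1}$. Every unitary that does not have $1$ in its
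spectrum is of the form $c(t)$ with $t \in A_\sa$, and $c(0)=-1$. It
follows that each $u \in U_0(A)$ is a product $c(t_1) \cdots c(t_M)$, where
$M$ can be taken as large as we like. Let $K_M$ be the scalar self-adjoint
$M \times M$ matrix with $0$ on the diagonal, $i$ everywhere above it, and
$-i$ everywhere below it.

\begin{lemma} \label{lm:cascade}
Let $t_1, \dots, t_M \in A_\sa$, and put $q = \diag(t_1,\dots,t_M)+K_M$.
Then $(0,\one_M,q)$ is cyclic, and
$$U(0,\one_M,q) = c(t_1)c(t_2) \cdots c(t_M).$$
The eigenvalues of the scalar matrix $K_M$ are simple.
\end{lemma}

\begin{proof}
For real $\lambda$ the matrix $q-\lambda+i\one_M\one_M^*$ is upper
triangular with diagonal entries $t_j-\lambda+i$, and so it is invertible.
This gives Lemma~\ref{lm:cyclic}~(ii). In particular, no eigenspace of
$K_M$ meets the hyperplane orthogonal to $\one_M$ non-trivially, which
proves the last claim.

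Take a solution of \eqref{eq:system}, and put
$$\psi_j = \xi - i\sum_{k \le j} x_k + i\sum_{k>j} x_k, \qquad
j = 0, \dots, M.$$
The $j$th row of $qx+\one_M\xi=0$ shows that $\psi_{j-1} = -(t_j-i)x_j$ and
$\psi_j = -(t_j+i)x_j$. Thus $\psi_{j-1} = c(t_j)\psi_j$. Since
$\psi_0 = \xi+i\eta$ and $\psi_M = \xi-i\eta$, the formula follows from
\eqref{eq:U}.
\end{proof}

\noindent Let $\cP_n(A)$ be the closure of the set of products
$\exp(ih_1) \cdots \exp(ih_n)$, with $h_j \in A_\sa$ and $\|h_j\| < \pi$.
Call $(b,v,q)$ a \emph{Jacobi triple} if $H$ is tridiagonal and all its
entries adjacent to the diagonal are invertible. Jacobi triples are
cyclic, because their square Krylov matrix is triangular with invertible
diagonal.

\begin{lemma} \label{lm:jacobi}
If $(b,v,q)$ is a Jacobi triple of size $N$, then $(-1)^N U(b,v,q)$
belongs to $\cP_{N+1}(A)$.
\end{lemma}

\begin{proof}
Index the rows and columns of $H$ by $0, \dots, N$. Let $H_j$ be the
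corner with indices $0, \dots, j$. It comes from a Jacobi triple. Put
$R_j = (H_j+iP)^{-1}$ and $U_j = 2i(R_j)_{00}-1$.

The entry $(R_j)_{0j}$ is invertible. This is clear for $j=0$. For $j>0$,
the matrix obtained from $H_j+iP$ by deleting row $j$ and column $0$ is
triangular with invertible diagonal, and $(R_j)_{0j}$ is the inverse of
its Schur complement. Similarly $(R_j)_{j0}$ is invertible. With
$\gamma = H_{j+1,j}$, block inversion of $H_{j+1}+iP$ gives
$$U_{j+1}-U_j = 2i\,(R_j)_{0j}\,\gamma^*\Sigma^{-1}\gamma\,(R_j)_{j0},$$
where $\Sigma$ is the (invertible) Schur complement of $H_j+iP$ in
$H_{j+1}+iP$. Hence $U_{j+1}-U_j$ is invertible. So is
$1+U_0 = 2i(b+i)^{-1}$. None of the $N+1$ unitaries $U_0$ and
$-U_j^*U_{j+1}$ therefore has $-1$ in its spectrum, and each of them is an
exponential with exponent of norm less than $\pi$. Their product is
$(-1)^NU_N$.
\end{proof}

\noindent The Lanczos algorithm turns a triple with an \emph{invertible}
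Krylov matrix into a Jacobi triple. The next result shows that right
invertibility is as good, up to approximation. The idea is to add a small
multiple of Lebesgue measure on $[1,2]$ to the spectral measure of $q$,
and then to pass to Gauss quadrature.

\begin{proposition} \label{prop:gauss}
Let $(b,v,q)$ be a triple of size $D$, and suppose that
$\kappa = (v,qv,\dots,q^{N-1}v)$ is right invertible. Then
$(-1)^NU(b,v,q) \in \cP_{N+1}(A)$.
\end{proposition}

\begin{proof}
For $\delta>0$ put
$s_j = v^*q^jv + \delta\int_1^2 \lambda^j \, d\lambda$, and set
$$S_\delta = (s_{j+k})_{j,k}, \qquad Q_\delta = (s_{j+k+1})_{j,k}, \qquad
v_\delta = (s_j)_j, \qquad 0 \le j,k \le N-1.$$
Then
$$S_\delta = \kappa^*\kappa+\delta S, \qquad
Q_\delta = \kappa^*q\kappa+\delta Q, \qquad
v_\delta = \kappa^*v+\delta \ell,$$
where $S$ and $Q$ are positive definite scalar matrices and $\ell$ is a
scalar column.

We first show that $(b,v_\delta,Q_\delta)$ is congruent to a Jacobi
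triple. By Cholesky factorization there is an upper triangular
$g \in M_N(A)$, with invertible diagonal entries, such that
$g^*S_\delta g=1$. Let $e_0, \dots, e_{N-1}$ be the standard basis of
$A^N$, and let $Z$ be the shift $e_k \mapsto e_{k+1}$, with
$Ze_{N-1}=0$. We have $v_\delta = S_\delta e_0$, and
$Q_\delta e_k = S_\delta Ze_k$ for $k \le N-2$. Hence
$$g^*v_\delta = g^{-1}e_0 = e_0g_{00}^{-1}, \qquad
g^*Q_\delta ge_k = g^{-1}Zge_k \quad (k \le N-2).$$
The last column has the invertible entry $g_{k+1,k+1}^{-1}g_{kk}$ in
position $k+1$ and zeros below that. As $g^*Q_\delta g$ is self-adjoint,
$(b,g^*v_\delta,g^*Q_\delta g)$ is a Jacobi triple. By
Lemma~\ref{lm:jacobi},
$(-1)^NU(b,v_\delta,Q_\delta) \in \cP_{N+1}(A)$.

It remains to let $\delta$ tend to $0$. Let $\sigma$ be a right inverse of
$\kappa$, and let $X$ be the kernel of $\kappa$, which is an orthogonal
summand of $A^N$. Consider the isomorphism
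$$\Phi_\delta \colon A^D \oplus X \to A^N, \qquad
\Phi_\delta(x,z) = \sigma x+\delta^{-1/2}z.$$
Then $\kappa\Phi_\delta(x,z) = x$, and $\delta^{1/2}\Phi_\delta$ converges
in norm to the map $(x,z) \mapsto z$. Therefore
$$\Phi_\delta^*Q_\delta\Phi_\delta \to q \oplus Q_X, \qquad
\Phi_\delta^*v_\delta \to (v,0),$$
where the compression $Q_X$ of $Q$ to $X$ is invertible. The limiting
triple is regular, and it has the same unitary as $(b,v,q)$ by
\eqref{eq:system}. Thus $U(b,v_\delta,Q_\delta) \to U(b,v,q)$.
\end{proof}

\section{Shortening a realization} \label{sec:short}

\noindent In this section we use the stable rank to reduce first the size
of a cyclic triple and then the length of its Krylov matrix. An arbitrary
congruence can destroy cyclicity, so some care is needed in the first
step.

\begin{lemma} \label{lm:eliminate}
Let $(b,v,q)$ be a cyclic triple of size $M \ge d+1$, and suppose that $q$
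has inertia at least $(p,n)$, with $p \ge d+1$. Then $U(b,v,q)$ is a limit
of unitaries $U(b',v',q')$, where $(b',v',q')$ is cyclic of size $M-1$ and
$q'$ has inertia at least $(p-1,n)$. The corresponding statement holds
with the roles of $p$ and $n$ interchanged.
\end{lemma}

\begin{proof}
Take $T \in M_{M,p}(A)$ with $T^*qT \ge 1$, and note that
$T^*q_+T \ge 1$, where $q_+$ is the positive part of $q$. Replacing $v$ by
$v+Tz$, for $z \in A^p$, changes the column $T^*q_+v \in A^p$ by
$(T^*q_+T)z$. Since $p \ge d$, we can make this column left invertible
with an arbitrarily small $z$. The triple stays cyclic and its unitary
moves as little as we please. We may therefore assume that $v^*q_+^2v$ is
invertible.

For $\Lambda>0$ put $g = (1+\Lambda q_+)^{1/2}$, $q_1 = gqg$ and
$v_1 = gv$. The function $\lambda \mapsto \lambda(1+\Lambda\lambda_+)$ is
a homeomorphism of $\R$. Hence $q_1$ and $q$ have the same eigenvectors in
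every representation, and $g$ multiplies each of them by a positive
number. So $(b,v_1,q_1)$ is cyclic by Lemma~\ref{lm:cyclic}~(ii).
Moreover,
$$v_1^*q_1v_1 = v^*q(1+\Lambda q_+)^2v \ge v^*qv+2\Lambda\, v^*q_+^2v,$$
which is positive and invertible when $\Lambda$ is large. Fix such a
$\Lambda$. Then $v_1$ is left invertible. After a unitary congruence,
provided by Lemma~\ref{lm:sr}~(i), we have
$$v_1 = \begin{pmatrix} \beta \\ 0 \end{pmatrix}, \qquad
q_1 = \begin{pmatrix} \alpha & \gamma^* \\ \gamma & r \end{pmatrix},$$
with $\alpha, \beta \in A$ positive and invertible.

Solve the first equation of the system \eqref{eq:system} for the first
coordinate of $x$, and substitute. The result is the system of the triple
$$b' = b-\beta\alpha^{-1}\beta, \qquad v' = -\gamma\alpha^{-1}\beta, \qquad
q' = r-\gamma\alpha^{-1}\gamma^*.$$
This triple is cyclic. For if $q'x=\lambda x$ and $v'^*x=0$ in some
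representation, then $\gamma^*x=0$ and $rx=\lambda x$. So $(0,x)$ is killed
by both $q_1-\lambda$ and $v_1^*$, whence $x=0$. By \eqref{eq:U} we have
$U(b',v',q') = U(b,v,q)$. Finally, $q$ is congruent to $\alpha \oplus q'$,
and Lemma~\ref{lm:inertia}~(ii) gives the claim about the inertia.

The other case is proved in the same way, with the negative part of $q$ in
place of $q_+$.
\end{proof}

\begin{lemma} \label{lm:krylov}
Let $(b,v,q)$ be a cyclic triple of size $D$. There are columns $v'$
arbitrarily close to $v$ for which $(v',qv',\dots,q^{D+d-2}v')$ is right
invertible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:cyclic}~(iii) and downward induction it is enough to
prove the following. If $N \ge D+d-1$ and $\kappa = (v,qv,\dots,q^Nv)$ is
right invertible, then $(v',\dots,q^{N-1}v')$ is right invertible for some
$v'$ arbitrarily close to $v$.

Let $e_0, \dots, e_N$ be the standard basis of $A^{N+1}$. As $\kappa$ is
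surjective, there is $Z \in M_{N+1}(A)$ with $q\kappa = \kappa Z$ and
$Ze_j = e_{j+1}$ for $j<N$. For $x = (x_1, \dots, x_N) \in A^N$ put
$z = e_0+\sum_{j=1}^N e_jx_j$ and $v' = \kappa z$. Then
$$(v',\dots,q^{N-1}v') = \kappa \begin{pmatrix} C(x) \\ C'(x) \end{pmatrix},
\qquad \text{where} \quad
\begin{pmatrix} C(x) \\ C'(x) \end{pmatrix} = (z,Zz,\dots,Z^{N-1}z)$$
and $C'(x)$ is the last row. We have $C(0)=1$ and $C'(0)=0$. So the map
$\tau(x) = C'(x)C(x)^{-1}$ is analytic near $0$, and its derivative at $0$
is the linear map
$$x \mapsto \Big(\sum_{j=1}^N (Z^k)_{Nj}\,x_j\Big)_{k=0}^{N-1}.$$
Here $(Z^k)_{Nj}$ is $0$ if $j+k<N$, and it is $1$ if $j+k=N$. The
derivative is thus triangular and bijective. By the inverse function
theorem, each sufficiently small row in $M_{1,N}(A)$ is of the form
$\tau(x)$ with $x$ small.

By Lemma~\ref{lm:sr}~(iv) there is a right invertible matrix
$\kappa' \in M_{D,N}(A)$ as close as we like to $\kappa\binom{1}{0}$. Using
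a right inverse of $\kappa$, write $\kappa' = \kappa\binom{Y}{Y'}$ with $Y$
close to $1$ and $Y'$ close to $0$. Choose a small $x$ with
$\tau(x) = Y'Y^{-1}$. Then $(v',\dots,q^{N-1}v') = \kappa'Y^{-1}C(x)$ is
right invertible.
\end{proof}

\begin{proposition} \label{prop:short}
Let $(b,v,q)$ be a cyclic triple of size $M$. Suppose that $q$ has inertia
at least $(p,n)$, where $p,n \ge d$ and $s = M-p-n \ge 0$. Then
$$(-1)^{s+3d-1}\,U(b,v,q) \in \cP_{s+3d}(A).$$
\end{proposition}

\begin{proof}
Lemma~\ref{lm:eliminate} lowers $p$ or $n$ by one and leaves $s$
unchanged, and $\cP_{s+3d}(A)$ is closed. By induction we may therefore
assume that $p=n=d$, so that the size is $D = s+2d$. Now apply
Lemma~\ref{lm:krylov}, and then Proposition~\ref{prop:gauss} with
$N = D+d-1 = s+3d-1$.
\end{proof}

\section{A diagonalization theorem for self-adjoint matrices}
\label{sec:diag}

\noindent In this section we work in $B = A_\omega$, which has stable rank
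at most $d$ by Lemma~\ref{lm:ultra}. For a self-adjoint element $a$ put
$$F_m(a) = \diag(a-1,a-2,\dots,a-m).$$
We shall prove that the signature of a large self-adjoint matrix can be
cancelled by that of some $F_m(a)$, with a loss that depends only on $d$.
The element $a$ is constructed inductively. Each step first produces a new
element that commutes with $a$, and then merges the two into one.

\begin{lemma} \label{lm:compress}
Let $C$ be a separable Abelian unital sub-\Cs{} of $B$. Let $k \ge d+4$,
$r \in M_k(B)_\sa$, and $f_1,f_2 \in B^k$. Then there is an isometry
$V \in B^k$ such that $f_1^*V = f_2^*V = 0$ and such that $V^*rV$ commutes
with $C$.
\end{lemma}

\begin{proof}
Let $c_1, \dots, c_l \in C$ be self-adjoint, and let $\ep>0$. By saturation
it suffices to find an isometry $V$ with $f_1^*V = f_2^*V = 0$ and
$\|[c_j,V^*rV]\| \le 2\ep\|r\|$ for all $j$.

Regard the elements of $C$ as functions on its spectrum. Choose positive
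$\varphi_1, \dots, \varphi_L \in C$, with $\sum_\lambda\varphi_\lambda^2=1$,
such that each $c_j$ varies by at most $\ep$ on the support of each
$\varphi_\lambda$. Write $\lambda \sim \mu$ if the supports of
$\varphi_\lambda$ and $\varphi_\mu$ meet. Use Lemma~\ref{lm:ultra} to
choose isometries $V_1, \dots, V_L \in B^k$, one after the other, such that
$V_\lambda$ is orthogonal to the four columns
$$f_1, \qquad f_2, \qquad \sum_{\mu<\lambda} V_\mu\varphi_\mu, \qquad
r\sum_{\mu<\lambda, \; \mu \not\sim \lambda} V_\mu\varphi_\mu.$$
(The point is that the number of constraints does not grow with $L$.) Put
$V = \sum_\lambda V_\lambda\varphi_\lambda$. Then $f_1^*V=f_2^*V=0$, and the
third constraint gives $V^*V = \sum_\lambda \varphi_\lambda^2 = 1$. The
fourth constraint gives
$$y := V^*rV = \sum_{\lambda \sim \mu}
\varphi_\lambda V_\lambda^*rV_\mu\varphi_\mu.$$

Fix $j$. If $\lambda \sim \mu$, then there is a real number $\gamma$ with
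$|c_j-\gamma| \le \ep$ on the supports of both $\varphi_\lambda$ and
$\varphi_\mu$. It follows term by term that the entire function
$z \mapsto \exp(izc_j)\,y\exp(-izc_j)$ has exponential type at most
$2\ep$. It is bounded by $\|r\|$ on the real line. By Bernstein's
inequality its derivative at $0$, which is $i[c_j,y]$, has norm at most
$2\ep\|r\|$.
\end{proof}

\begin{lemma} \label{lm:sort}
Let $Y$ be a compact Hausdorff space, let $G = \diag(g_1,\dots,g_l)$ with
real-valued $g_k \in C(Y)$, and let $\ep>0$. Then there are a real-valued
$a \in C(Y)$ and $R_+,R_- \in M_l(C(Y))$ with
$$R_+^*F_l(a)R_+ \ge G-\ep, \qquad R_-^*F_l(a)R_- \le G+\ep.$$
\end{lemma}

\begin{proof}
Let $p(x)$ and $n(x)$ be the number of indices $k$ with $g_k(x) \ge \ep$,
respectively with $g_k(x) \le -\ep$. These functions are upper
semicontinuous, and $p+n \le l$. A partition of unity therefore gives a
continuous function $a$ with
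$$p < a < l+1-n.$$
Put $F = F_l(a)$. The first $p(x)$ diagonal entries of $F(x)$ are positive,
and the last $n(x)$ are negative.

Let $W$ be the scalar matrix $(k^j)_{j,k=1}^l$. By Vandermonde's formula,
each square submatrix of $W$ with consecutive rows is invertible. Let
$I \subseteq \{1,\dots,l\}$. On the compact set where $g_k \ge \ep$ for all
$k \in I$ we have $p \ge |I|$, so the principal submatrix of $W^*F_+^3W$
with index set $I$ is positive definite there. There are only finitely
many sets $I$. Hence, with $\chi = (G-\ep)_+^{1/2}$, there is $\Lambda>0$
such that
$$\Lambda^2\chi W^*F_+^3W\chi \ge \chi^2 \ge G-\ep.$$
Take $R_+ = \Lambda F_+W\chi$. The same argument, using the last rows of
$W$, shows that $R_- = \Lambda F_-W(-G-\ep)_+^{1/2}$ satisfies
$R_-^*FR_- \le -(-G-\ep)_+ \le G+\ep$ for large $\Lambda$.
\end{proof}

\begin{proposition} \label{prop:diag}
Let $q \in M_M(B)_\sa$, and suppose that $q^2+vv^*$ is invertible for some
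$v \in B^M$. Let $C$ be a separable Abelian unital sub-\Cs{} of $B$, and
let $0 \le m \le M-d-3$. Then there is $a \in B_\sa \cap C'$ such that
$q \oplus (-F_m(a))$ has inertia at least $(m,m)$.
\end{proposition}

\begin{proof}
For $m=0$ take $a=0$. Suppose that $a$ has been found for some $m$ with
$k := M-m \ge d+4$. We construct an element $a'$ that works for $m+1$. Put
$Q = q \oplus (-F_m(a))$, and let $T_\pm$ be as in
Definition~\ref{def:inertia} for $Q$.

\emph{Step 1.} We split off the definite parts. Put $T = (T_+,T_-)$. The
two diagonal blocks of $T^*QT$ are definite and of opposite signs, so
$T^*QT$ is invertible. Hence $B^{M+m}$ is the direct sum of the range of
$T$, which is free of rank $2m$, and the kernel of $T^*Q$. The kernel is
free of rank $k$ by Lemma~\ref{lm:sr}~(ii). So there is
$W \in M_{M+m,k}(B)$ such that $(T,W)$ is invertible and $T^*QW=0$. Put
$r = W^*QW$.

\emph{Step 2.} We gain one definite direction of each sign. At each point
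of the spectrum of $a$ at most one diagonal entry of $F_m(a)$ vanishes.
Hence $F_m(a)^2+\one_m\one_m^*$ is invertible. With $E_1 = (v,0)$ and
$E_2 = (0,\one_m)$ in $B^{M+m}$, it follows that $Q^2+E_1E_1^*+E_2E_2^*$ is
invertible. Lemma~\ref{lm:compress} gives an isometry $V \in B^k$ such that
$E_1^*WV = E_2^*WV = 0$ and such that $y = V^*rV$ commutes with $C$ and with
$a$.

The column $x = WV$ is left invertible, so
$x^*Q^2x = x^*(Q^2+E_1E_1^*+E_2E_2^*)x$ is invertible. Thus $Qx$ is left
invertible, and so is $(T,W)^*Qx = (0,rV)$. Choose $V' \in B^k$ with
$V'^*rV=1$. The value of the form $r \oplus (-y)$ on the column
$(V \pm \theta V',1)$ is
$$\pm 2\theta+\theta^2V'^*rV',$$
which is definite of sign $\pm$ for small $\theta>0$. Adjoin the columns
$(W(V \pm \theta V'),1)$ to $(T_\pm,0)$. Since $T^*QW=0$, we conclude that
$$Q \oplus (-y) = q \oplus (-G), \qquad G = F_m(a) \oplus y,$$
has inertia at least $(m+1,m+1)$.

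\emph{Step 3.} We merge $a$ and $y$. Let $\binom{X_\pm}{Y_\pm}$ be matrices
with $m+1$ columns such that
$$X_+^*qX_+-Y_+^*GY_+ \ge 1, \qquad X_-^*qX_--Y_-^*GY_- \le -1,$$
and choose $\ep>0$ with $\ep\|Y_\pm\|^2 \le 1/2$. Apply
Lemma~\ref{lm:sort} to $G$ in the Abelian \Cs{} $C^*(C,a,y)$. We obtain a
self-adjoint element $a'$ in this algebra and matrices $R_\pm$. With
$F = F_{m+1}(a')$ we have
$$X_+^*qX_+-(R_-Y_+)^*F(R_-Y_+) \ge \tfrac12, \qquad
X_-^*qX_--(R_+Y_-)^*F(R_+Y_-) \le -\tfrac12.$$
So $q \oplus (-F)$ has inertia at least $(m+1,m+1)$, and $a'$ commutes with
$C$.
\end{proof}

\section{The main result: finite stable rank implies finite exponential
rank} \label{sec:main}

\noindent It remains to observe that adding $-F_m(a)$ to the matrix of
Lemma~\ref{lm:cascade} corresponds, up to congruence and a perturbation of
rank two, to multiplying the unitary by one exponential.

\begin{theorem} \label{thm:main}
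Let $A$ be a unital \Cs{} with $\sr(A) \le d < \infty$. Let
$u \in U_0(A)$, let $\mathcal F \subseteq A$ be a finite set of commuting
normal elements, and let $\ep>0$. Then there are self-adjoint elements
$h_1, \dots, h_{4d+5}$ and $h$ in $A$ such that
\begin{enumerate}
\item[(i)] $\|u-\exp(ih_1) \cdots \exp(ih_{4d+5})\exp(ih)\| < \ep$,
\item[(ii)] $\|h_j\| < \pi$ for all $j$,
\item[(iii)] $\|[h,x]\| < \ep$ for all $x \in \mathcal F$.
\end{enumerate}
In particular, $\cer(A) \le 4d+6+\ep$.
\end{theorem}

\begin{proof}
Put $B = A_\omega$, and let $C$ be the Abelian \Cs{} generated by
$\mathcal F$ and $1$. Write $u = c(t_1) \cdots c(t_M)$ with
$t_j \in A_\sa$ and $M \ge 2d+4$. Put
$$q = \diag(t_1,\dots,t_M)+K_M, \qquad m = M-d-3 \ge d+1.$$
By Lemma~\ref{lm:cascade} and Proposition~\ref{prop:diag} there is
$a \in B_\sa \cap C'$ such that $q \oplus (-F_m(a))$ has inertia at least
$(m,m)$.

Let $\mu_1 < \cdots < \mu_m$ be the eigenvalues of $K_m$, cf.\
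Lemma~\ref{lm:cascade}. Choose a $C^1$-function $\varphi \colon \R \to \R$
with strictly positive derivative and with $\varphi(j) = \mu_j$ for
$j=1,\dots,m$. Put $t = -\varphi(a)$. Then $\diag(t,\dots,t)+K_m$ is
unitarily equivalent to the diagonal matrix with entries
$$\varphi(j)-\varphi(a) = (j-a)\,\psi_j(a), \qquad j = 1, \dots, m,$$
where each $\psi_j$ is a strictly positive continuous function. It is
therefore congruent to $-F_m(a)$.

Consider now the matrix
$$\widetilde q = \diag(t_1,\dots,t_M,t,\dots,t)+K_{M+m}.$$
It equals $q \oplus \big(\diag(t,\dots,t)+K_m\big)+fg^*+gf^*$, where
$f = (i\one_M,0)$ and $g = (0,\one_m)$. By Lemma~\ref{lm:inertia}~(i) it has
inertia at least $(m-1,m-1)$. By Lemma~\ref{lm:cascade} the triple
$(0,\one_{M+m},\widetilde q\,)$ is cyclic, and its unitary is $u\,c(t)^m$.
Apply Proposition~\ref{prop:short} in $B$, with
$$s = (M+m)-2(m-1) = d+5.$$
As $s+3d-1 = 4d+4$ is even, we get $u\,c(t)^m \in \cP_{4d+5}(B)$.

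The function $c$ has a continuous logarithm on $\R$. So
$c(t)^m = \exp(-ih)$ for a self-adjoint element $h \in C^*(a,1)$, and $h$
commutes with $\mathcal F$. This proves (i)--(iii) with $h_j$ and $h$ in
$B$. Represent these finitely many elements by bounded sequences of
self-adjoint elements of $A$. The strict inequalities (i)--(iii) then hold
in $A$ for all indices in some member of $\omega$.
\end{proof}

\begin{remark} \label{rem:sharp}
No bound on $\|h\|$ is possible, since $C([0,1])$ has stable rank one and
contains unitaries of arbitrarily large exponential length. Nor can the
bound on the exponential rank be sublinear in $d$. The stable rank of
$C(X) \otimes M_2$ is at most $\dim(X)/4+2$ by \cite{Rie}, while its
exponential rank, for compact manifolds $X$, grows at least linearly with
$\dim(X)$ by \cite{Phi:howmany}.
\end{remark}

\section{Applications} \label{sec:appl}

\noindent Both ranks of a non-unital \Cs{} are defined through its
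unitization, so the estimate $\cer(A) \le 4\,\sr(A)+6+\ep$ holds for all
\Cs s. It applies, for example, to Villadsen's simple AH-algebras of each
finite stable rank, \cite{Vil}. By polar decomposition it also shows that
each element of the identity component of the invertible group of a unital
\Cs{} $A$ is a product of $4\,\sr(A)+8$ exponentials.

Phillips' theorem that large matrix algebras over $C(X)$ have universally
bounded exponential rank extends, with a larger constant, to all
coefficient algebras of finite stable rank.

\begin{corollary} \label{cor:matrix}
If $\sr(A) \le d$, then
$$\cer(M_n(A)) \le 4\Big\lceil \frac{d-1}{n} \Big\rceil+10+\ep.$$
In particular, $\cer(M_n(A)) \le 14+\ep$ for all $n \ge d-1$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with Rieffel's formula
$\sr(M_n(A)) = \lceil (\sr(A)-1)/n \rceil+1$, \cite[Theorem~6.1]{Rie}.
\end{proof}

\noindent Condition (iii) of Theorem~\ref{thm:main} makes the long factor
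almost invisible under conjugation. As a result, $U_0(A)$ acts with bounded
orbits on commuting normal elements, although the group itself may be
unbounded.

\begin{corollary} \label{cor:orbit}
Let $A$ be unital with $\sr(A) \le d$, let $u \in U_0(A)$, let $\mathcal F$
be a finite set of commuting normal elements, and let $\ep>0$. There is a
product $w$ of $4d+5$ exponentials, with exponents of norm less than $\pi$,
such that $\|uxu^*-wxw^*\| < \ep$ for all $x \in \mathcal F$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with a smaller tolerance, put
$w = \exp(ih_1) \cdots \exp(ih_{4d+5})$, and use that
$\|[\exp(ih),x]\| \le \|[h,x]\|$.
\end{proof}

\noindent The \emph{rectifiable distance} between two homotopic projections
is the infimum of the lengths of the paths of projections that join them.
Its supremum is the \emph{projective length} of the algebra. Phillips
showed in \cite{Phi:rect} that there is no universal bound on this distance.
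Bounds for particular classes are given in \cite{Zhang} and
\cite{Phi:Oinfty}.

\begin{corollary} \label{cor:length}
Let $A$ be unital with $\sr(A) \le d$.
\begin{enumerate}
\item[(i)] The projective length of $A$ is at most $(4d+5)\pi$.
\item[(ii)] If $u \in U_0(A)$ and $v$ is any unitary in $A$, then
$\cel(uvu^*v^*) \le (8d+10)\pi$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i). Two homotopic projections are of the form $p$ and $upu^*$, with
$u \in U_0(A)$. Take $w$ as in Corollary~\ref{cor:orbit} for
$\mathcal F = \{p\}$. For a projection $p'$ and a self-adjoint element $k$,
the path $\exp(isk)p'\exp(-isk)$, $0 \le s \le 1$, has length
$\|[k,p']\| \le \|k\|$. Hence $p$ is joined to $wpw^*$ by a path of length at
most $(4d+5)\pi$. The rectifiable distance from $wpw^*$ to $upu^*$ tends to
$0$ with $\ep$.

(ii). Take $w$ as in Corollary~\ref{cor:orbit} for $\mathcal F = \{v\}$. Then
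$uvu^*v^*$ is within $\ep$ of $w\,(vw^*v^*)$, and both factors have
exponential length at most $(4d+5)\pi$. The claim follows because $\cel$ is
continuous on $U_0(A)$.
\end{proof}

\end{document}
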